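\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\vel}{{\mathsf v}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Dirac equation with moving Coulomb centers]
{Asymptotic completeness for the Dirac equation with moving Coulomb
centers in~$\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
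We prove asymptotic completeness for the equation
\[
i\partial_t\psi=\Big(-i\alpha\cdot\nabla+\beta+\sum_{j=1}^N V_j(t,x)\Big)\psi,
\]
where the $V_j$ are the Li\'enard--Wiechert potentials of point nuclei moving
with distinct constant velocities. The Coulomb singularities and tails are not
cut off, and the coupling constants may be any numbers in $(-\sqrt3/2,\sqrt3/2)$.
We also prove that $H^1$ solutions remain bounded in $H^1$ for all time.
\end{abstract}

\maketitle

\section{Introduction}

A relativistic electron in the field of $N$ uniformly moving nuclei obeys the
Dirac equation
\begin{equation}\label{eq:dirac}
i\partial_t\psi=\Big(D_0+\sum_{j=1}^N V_j(t,x)\Big)\psi,\qquad
D_0=\alpha\cdot p+\beta,\quad p=-i\nabla,
\end{equation}
on $L^2(\R^3;\C^4)$. The mass and the speed of light are equal to one. The $j$th
nucleus is at $q_j(t)=a_j+tv_j$, and
\begin{equation}\label{eq:Vj}
V_j(t,x)=-\kappa_j\,\frac{1-\alpha\cdot v_j}{\rho_j(x-q_j(t))},\qquad
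\rho_j(z)=\sqrt{(1-|v_j|^2)|z|^2+(v_j\cdot z)^2},
\end{equation}
is the Lorentz transform of the Coulomb potential $-\kappa_j/|x|$. This is the
standard model of relativistic ion--atom collisions, see~\cite{Eich}. The problem
of asymptotic completeness asks whether every solution eventually splits into
waves bound to the individual nuclei and a wave that escapes from all of them.

The nonrelativistic version is known as the charge transfer model, and its
scattering theory is well developed. Completeness was proved for short-range
potentials in \cite{Yaj}, \cite{Hag} and~\cite{Graf1}, and for long-range
potentials in~\cite{Wul}. Scalar kinetic energies other than $p^2$ are treated
in~\cite{Ziel}, and dispersive estimates in~\cite{RSS}. For the wave and
Klein--Gordon equations with rapidly decaying scalar moving potentials see
\cite{Chen} and~\cite{CJ}.

For the Dirac equation, the scattering theory of a single nucleus is
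classical~\cite{DV}, \cite{ET}. With several moving nuclei, the propagator was
constructed by Kato and Yajima~\cite{KY}, but we know of no earlier proof of
completeness. The purpose of this paper is to give one.

Let $\cH$ and $\cH_0$ be the spaces of $L^2$ solutions of \eqref{eq:dirac} and of
the free equation $i\partial_t\phi=D_0\phi$. For $1\le j\le N$, let $\cH_j$ consist
of those solutions of $i\partial_t\phi=(D_0+V_j)\phi$ which, in the rest frame of
the nucleus, lie in the closed span of the bound states of $D_0-\kappa_j/|x|$. All
of these are Hilbert spaces under the conserved $L^2$ norm. Put
\[
\vartheta_k(y)=\kappa_k\,\frac{1-v_k\cdot y}{\rho_k(y-v_k)},\qquad
\vartheta=\sum_{k=1}^N\vartheta_k,\qquad c_j=\sum_{k\ne j}\vartheta_k(v_j).
\]
For $|y|<1$, the number $\vartheta_k(y)$ is $\kappa_k$ divided by the relative speed
of $y$ and $v_k$.

\begin{theorem}\label{thm:main}
Assume that for all $j\ne k$ and $t\in\R$
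\begin{equation}\label{eq:ass}
|\kappa_j|<\frac{\sqrt3}{2},\qquad |v_j|<1,\qquad v_j\ne v_k,\qquad q_j(t)\ne q_k(t).
\end{equation}
Then for every $\psi\in\cH$ there are unique $\phi_j\in\cH_j$, $0\le j\le N$, such that
\begin{equation}\label{eq:main}
\lim_{t\to+\infty}\Big\|\psi(t)-t^{i\vartheta(x/t)}\phi_0(t)
-\sum_{j=1}^N t^{ic_j}\phi_j(t)\Big\|_{L^2}=0 .
\end{equation}
The map $\psi\mapsto(\phi_0,\dots,\phi_N)$ is unitary from $\cH$ onto
$\cH_0\oplus\dots\oplus\cH_N$. The same holds as $t\to-\infty$, with the phases
$|t|^{-i\vartheta(x/t)}$ and $|t|^{-ic_j}$.
\end{theorem}

In particular, the multichannel scattering operator of \eqref{eq:dirac} is unitary.
The logarithmic phases are of Dollard type, and they correspond to the Coulomb
boundary conditions of~\cite{Eich}.

The principal obstacle is at high frequencies. A potential does not become a small
perturbation of $D_0$ at high energy (see~\cite{EGG} for the static case), and a
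Coulomb singularity deflects waves of every frequency through large angles. Each
deflection by a moving nucleus changes the energy by a Doppler factor. One must
therefore exclude waves that travel from one nucleus to another forever. This is
done by the following estimate, in which $\cV=\{v_1,\dots,v_N\}$.

\begin{theorem}\label{thm:energy}
Under the conditions \eqref{eq:ass}, every $\psi\in\cH$ with $\psi(0)\in H^1$ satisfies
\[
\sup_{t\in\R}\|\psi(t)\|_{H^1}\le C\|\psi(0)\|_{H^1}.
\]
Moreover, for each compact set $K\subset\R^3\setminus\cV$,
\[
\int_1^\infty\Big\|\one_K\Big(\frac xt\Big)\Big(\nabla+\frac xt\,\partial_t\Big)
\psi(t)\Big\|_{L^2}^2\,\frac{dt}{t}\le C_K\|\psi(0)\|_{H^1}^2 .
\]
\end{theorem}

\begin{remark}
The bound on $\kappa_j$ allows atomic numbers up to $118$. It ensures that the
Dirac--Coulomb operator has domain $H^1$. We do not treat larger couplings,
accelerated nuclei, or nuclei with equal velocities.
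\end{remark}

To prove Theorem~\ref{thm:energy} we divide space-time into narrow cones around the
world lines and their complement. We then differentiate $\psi$ along the gradient of
a concave homogeneous function which, in each cone, is the rest time of the nucleus.
This derivative commutes with the singularities. The use of such functions is due to
Graf \cite{Graf1}, \cite{Graf2} and Yafaev~\cite{Yaf}. Their positivity argument does
not apply as it stands, because the Dirac energy has no sign. We recover positivity
from the conserved charge of the differentiated solution, by means of an identity of
Gordon type.

Away from the nuclei we combine Enss's argument with outgoing states~\cite{Enss} and
the Lorentz vector fields of Klainerman~\cite{Kl}. Near a nucleus we use an asymptotic
energy and a Deift--Simon limit~\cite{DS}, as in the nonrelativistic long-range
theory~\cite{DG}. A change of gauge handles the thresholds $\pm1$, where the bound
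states accumulate.

\section{Notation and basic facts}

We assume \eqref{eq:ass} throughout. Time reversal replaces $v_j$ by $-v_j$ and
conjugates the phases, so we only consider $t\to+\infty$. The norm $\|\cdot\|$ is that
of $L^2(\R^3)$. For spinor-valued functions the symbols $O$ and $o$ refer to this norm.
We write
\[
y=x/t,\qquad Y=\nabla+y\,\partial_t,
\]
and functions of $y$ act by multiplication.

Greek indices run from $0$ to $3$, with $x^0=t$, and are raised with the metric
$m=\mathrm{diag}(1,-1,-1,-1)$. Repeated indices are summed, including the spatial
indices $a,b\in\{1,2,3\}$. Put $\alpha^0=I$, $(\alpha^1,\alpha^2,\alpha^3)=\alpha$, and
$\gamma^\mu=\beta\alpha^\mu$, so that
$\gamma^\mu\gamma^\nu+\gamma^\nu\gamma^\mu=2m^{\mu\nu}$. Our potentials have the form
$V=\alpha^\mu A_\mu$ with $A_\mu$ real, and
\[
\cD_A:=\gamma^\mu(i\partial_\mu-A_\mu)-1=\beta\,(i\partial_t-D_0-V).
\]
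If $\cD_A\psi=0$, then $\cD_{A-\partial\Gamma}(e^{i\Gamma}\psi)=0$. A \emph{frame} is an
orthochronous inertial frame. Under a change of frame $A$ transforms as a covector and
spinors are multiplied by a constant matrix. The form of \eqref{eq:dirac},
\eqref{eq:Vj} and the conditions \eqref{eq:ass} are preserved.

We quote the following facts about $h=D_0-\kappa/|x|$ with $|\kappa|<\sqrt3/2$; see
\cite{LR} and \cite[Chapters 4 and 7]{Th}. The operator $h$ is self-adjoint on $H^1$.
Its spectrum in $(-1,1)$ is discrete. All of its eigenvalues lie in $(-1,1)$, and the
eigenfunctions decay exponentially. For $F\in C_0^\infty(\R)$, a Lipschitz function $w$,
and a bounded self-adjoint operator $B$, the Fourier representation of $F(h)$ gives
\begin{equation}\label{eq:comm}
\|[F(h),w]\|\le C_F\|\nabla w\|_\infty,\qquad \|F(h+B)-F(h)\|\le C_F\|B\|.
\end{equation}

The next lemma is essentially contained in~\cite{KY}. A proof of the form used here is
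given in the appendix.

\begin{lemma}\label{lem:prop}
Let $V=\sum_{j\in J}V_j+B$, where $J\subset\{1,\dots,N\}$ and $B=\alpha^\mu B_\mu$ is
smooth. Assume that $B$ and all its derivatives are bounded on bounded time intervals.

\textup{(a)} The equation $i\partial_t\psi=(D_0+V)\psi$ has a unitary propagator
$U(t,s)$, which is locally uniformly bounded on $H^1$. Solutions with $H^1$ data belong
to $C(H^1)\cap C^1(L^2)$. We call them \emph{regular}.

\textup{(b)} Duhamel's formula holds for distributional solutions in $C(L^2)$ with a
source in $L^1_{\rm loc}(L^2)$.

\textup{(c)} Solutions propagate with speed at most one.

\textup{(d)} If $B=0$, the space of $L^2$ solutions and its norm do not depend on the
frame.
\end{lemma}

Part (b) yields Cook's criterion. If $\int_s^\infty\|\cD_A\Phi(t)\|\,dt<\infty$, then
there is a solution $\Psi$ of $\cD_A\Psi=0$ with
\begin{equation}\label{eq:cook}
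\|\Psi(t)-\Phi(t)\|\le\int_t^\infty\|\cD_A\Phi(t')\|\,dt',\qquad t\ge s.
\end{equation}

We shall work in several frames, and need a notion of decay that is common to all of
them. Say that $f\in L^2_{\rm loc}(\R^4)$ is \emph{small along} $Z\in\R^4\setminus\{0\}$
if $Z$ has a neighborhood $\mathcal O$ with
\[
\int_{T\mathcal O}|f|^2\,dt\,dx=o(T),\qquad T\to\infty.
\]
This property is invariant under changes of frame, including translations. If
$\|f(t)\|\to0$ in some frame, then $f$ is small along every future causal vector.

\begin{lemma}\label{lem:small}
A solution $\psi\in\cH$ is small along $(1,y_0)$ if and only if
$\|\one_{|y-y_0|\le\delta}\psi(t)\|\to0$ for some $\delta>0$. If $\psi$ is small along
every future causal vector, then $\psi=0$.
\end{lemma}

\begin{proof}
The ``if'' part follows by integration in $t$. Conversely, by finite speed of
propagation,
\[
\|\one_{|x-ty_0|\le\delta t}\,\psi(t)\|^2\le\frac1{\delta t}\int_{(1-\delta)t}^t
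\|\one_{|x-ty_0|\le2\delta t}\,\psi(s)\|^2\,ds .
\]
The region of integration lies in $t\mathcal O$ when $\delta$ is small. For the last
claim, cover the ball $|y|\le1$ by finitely many such neighborhoods. Finite speed of
propagation also gives $\|\one_{|y|\ge1+\delta}\psi(t)\|\to0$ for every $\delta>0$.
Hence $\|\psi(t)\|\to0$, and this norm is constant.
\end{proof}

Multiplying a solution by a function of $y$ produces an error of size $1/t$, which is
not integrable. The following correction replaces this error by one involving $Y$.

\begin{lemma}\label{lem:cut}
Let $\phi$ be a regular solution of $\cD_{A'}\phi=0$. Let $b$ be a smooth scalar
function such that $A-A'$ is smooth near $\supp b$. Put
\[
\xi_\mu=i\partial_\mu b-(A_\mu-A'_\mu)b,\qquad
\Phi=b\phi+\tfrac12\gamma^\mu\xi_\mu\phi .
\]
Then
\begin{equation}\label{eq:cut}
\cD_A\Phi=\xi^\nu(i\partial_\nu-A'_\nu)\phi+\tfrac12\gamma^\nu\gamma^\mu
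\big(i\partial_\nu\xi_\mu-(A_\nu-A'_\nu)\xi_\mu\big)\phi,
\end{equation}
and $\xi^\nu\partial_\nu=(\xi_0+y_a\xi_a)\partial_t-\xi_aY_a$.
\end{lemma}

\begin{proof}
First, $\cD_A(b\phi)=\gamma^\mu\xi_\mu\phi$. With $P_\nu=i\partial_\nu-A'_\nu$ we have
$\gamma^\nu P_\nu\phi=\phi$, and therefore
\[
\gamma^\nu\gamma^\mu\xi_\mu P_\nu\phi=2\xi^\nu P_\nu\phi-\gamma^\mu\xi_\mu\phi .
\]
It follows that $\cD_A(\frac12\gamma^\mu\xi_\mu\phi)$ equals the right-hand side of
\eqref{eq:cut} minus $\gamma^\mu\xi_\mu\phi$. The last claim is immediate from the
definition of $Y$.
\end{proof}

The main estimate is the following slight extension of Theorem~\ref{thm:energy}. Its
proof occupies Section~\ref{sec:key}.

\begin{prop}\label{prop:key}
Let $V$ be as in Lemma~\ref{lem:prop} for $t\ge t_0>0$, and assume that
\begin{equation}\label{eq:symbol}
|\partial_{t,x}^\sigma B|\le C_\sigma t^{-1-|\sigma|}\qquad\text{for all }\sigma.
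\end{equation}
Let $K\subset\R^3$ be a compact set containing no $v_j$ with $j\in J$. Then all regular
solutions satisfy
\[
\sup_{t\ge t_0}\|\psi(t)\|_{H^1}^2+\int_{t_0}^\infty\|\one_K(y)Y\psi(t)\|^2\,\frac{dt}t
\le C\|\psi(t_0)\|_{H^1}^2 .
\]
\end{prop}

\section{Away from the nuclei}

In this section we construct the wave operator $\Omega_0$ of the free channel. We then
show that solutions orthogonal to its range concentrate near the nuclei.

Let $\vel=pD_0^{-1}$. For bounded continuous $\omega$ and $\phi\in\cH_0$,
\begin{equation}\label{eq:vel}
\omega(y)\phi(t)=\omega(\vel)\phi(t)+o(1).
\end{equation}
Indeed, split $\phi$ according to the sign of $D_0$ and use
\[
e^{\pm it\la p\ra}\,\frac xt\,e^{\mp it\la p\ra}=\frac xt\pm\frac p{\la p\ra}.
\]
The components of $\vel$ commute with each other and with $D_0$, and their joint
spectral measure has no atoms.

\begin{lemma}\label{lem:out}
Given $\chi_1\in C_0^\infty(\R^3\setminus\cV)$, there are $s_0$ and $C$ such that the
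following holds for $s\ge s_0$. If $\phi\in\cH_0$ and $\phi(s)\in H^1$ has compact
support, then there is $\Psi\in\cH$ with
\begin{gather}
\Psi(t)=\chi_1(y)\,(t/s)^{i\vartheta(y)}\phi(t)+o(1),\label{eq:out1}\\
\|\Psi(s)-\chi_1\phi(s)\|\le C\big(\|Y\phi(s)\|+s^{-1}\|\phi(s)\|_{H^1}\big).
\label{eq:out2}
\end{gather}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cut} with $A'=0$, with $A$ the potential of \eqref{eq:dirac}, and
with $b=\chi_1(y)(t/s)^{i\vartheta(y)}$. For $t\ge s_0$ the support of $b$ is at distance
$\gtrsim t$ from the nuclei. There $A$ obeys the bounds \eqref{eq:symbol}, and by
\eqref{eq:Vj}
\[
A_0+y_aA_a=-\vartheta(y)/t+O(t^{-2}).
\]
Since $(\partial_t+y\cdot\nabla)b=i\vartheta b/t$, we obtain, with $\ell=1+\log(t/s)$,
\[
|\xi_0+y_a\xi_a|\les t^{-2},\qquad |\xi|\les\ell\,t^{-1},\qquad
|\partial\xi|\les\ell^2t^{-2}.
\]
Each $(tY_a-\frac12\alpha^a)\phi$ solves the free equation, so its norm is constant. Hence
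\[
t\|Y\phi(t)\|\le s\|Y\phi(s)\|+C\|\phi\|.
\]
The $H^1$ norm of $\phi$ is constant as well. Therefore \eqref{eq:cut} gives
\[
\|\cD_A\Phi(t)\|\les\frac{\ell^2}{t^2}\big(s\|Y\phi(s)\|+\|\phi(s)\|_{H^1}\big).
\]
Now $\int_s^\infty\ell^2t^{-2}\,dt\les s^{-1}$ and $\|\Phi-b\phi\|\les\ell t^{-1}\|\phi\|$.
The lemma follows from \eqref{eq:cook}.
\end{proof}

\begin{cor}\label{cor:free}
There is an isometry $\Omega_0:\cH_0\to\cH$ such that
\[
(\Omega_0\phi)(t)=t^{i\vartheta(y)}\phi(t)+o(1).
\]
The solution $\Psi$ of Lemma~\ref{lem:out} lies in $\Ran\Omega_0$.
\end{cor}

\begin{proof}
The set of $\phi\in\cH_0$ for which such a solution $\Omega_0\phi$ exists is a closed
subspace, and $\Omega_0$ is isometric on it. Put $\omega=\chi_1s^{-i\vartheta}$. By
\eqref{eq:vel} and \eqref{eq:out1}, this subspace contains $\omega(\vel)\phi$ for $\phi$
as in Lemma~\ref{lem:out}, and $\Psi=\Omega_0\,\omega(\vel)\phi$. These vectors span a
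dense subspace as $\chi_1$ varies, because $\vel$ has no atoms.
\end{proof}

\begin{prop}\label{prop:away}
For all $\psi\in\cH$ and all compact $K\subset\R^3\setminus\cV$,
\[
\limsup_{t\to\infty}\|\one_K(y)\psi(t)\|^2\le\|\Omega_0^*\psi\|\,\|\psi\| .
\]
In particular, if $\psi\perp\Ran\Omega_0$, then $\psi$ is small along $(1,y_0)$ for every
$y_0\notin\cV$.
\end{prop}

\begin{proof}
Both sides are continuous in $\psi$, so we may assume that $\psi$ is regular. Choose
$\chi,\chi_1\in C_0^\infty(\R^3\setminus\cV)$ with values in $[0,1]$, such that $\chi=1$
near $K$ and $\chi_1=1$ on $\supp\chi$. For large $s$, let $\phi$ be the free solution with
$\phi(s)=\chi^2\psi(s)$. The potential and the derivatives of $\chi(y)$ are $O(1/s)$ on
the support of $\chi(y)$. Thus
\[
Y\phi(s)=\chi^2Y\psi(s)+O(1/s).
\]
Also, $\|\phi(s)\|_{H^1}$ is bounded uniformly in $s$, by Proposition~\ref{prop:key}.

Let $\Psi$ be given by Lemma~\ref{lem:out}. Then $\Psi\in\Ran\Omega_0$ and
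$\|\Psi\|\le\|\psi\|$. By \eqref{eq:out2},
\[
\|\chi\psi(s)\|^2=\la\psi(s),\phi(s)\ra
\le\|\Omega_0^*\psi\|\,\|\psi\|+C\big(\|\chi Y\psi(s)\|+s^{-1}\big).
\]
If $\delta$ is small, finite speed of propagation gives
$\|\one_K(y)\psi(t)\|\le\|\chi\psi(s)\|$ for all $s\in[(1-\delta)t,t]$. Average over these
$s$. The average of $\|\chi Y\psi(s)\|$ tends to zero by Proposition~\ref{prop:key}.
\end{proof}

\section{Near a nucleus}

Fix $j$. In this section $(t,x)$ are coordinates in the rest frame of the $j$th nucleus,
which is at $x=0$, and $h=D_0-\kappa_j/|x|$. By Lemma~\ref{lem:prop}(d) we may identify
$\cH_j$ with the point spectral subspace of $h$.

Choose $0<\delta<1/8$ and $t_0\ge1$ so that the other nuclei are at distance $\gtrsim t$
from the cone $|y|\le4\delta$, $t\ge t_0$. Their total potential $\tilde A$ satisfies
\eqref{eq:symbol} in this cone. Put
\[
\Gamma(t,x)=\Gamma_0+\int_{t_0}^t\tilde A_0(s,0)\,ds+x_a\tilde A_a(t,0),
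\]
with a constant $\Gamma_0$ to be chosen below. Then $\tilde A-\partial\Gamma$ vanishes at
$x=0$. Multiply it by a smooth cut-off in $y$ that equals one for $|y|\le3\delta$ and is
supported in $|y|<4\delta$. This defines a potential $B=\alpha^\mu B_\mu$ satisfying
\eqref{eq:symbol} and
\begin{equation}\label{eq:Bsmall}
|B(t,x)|\les t^{-2}\min(|x|,t).
\end{equation}
For $\psi\in\cH$, the function $e^{i\Gamma}\psi$ solves
\begin{equation}\label{eq:one}
i\partial_t\phi=(h+B(t))\phi
\end{equation}
in the cone $|y|<3\delta$. Fix $\chi\in C_0^\infty(\{|y|<2\delta\})$ with $0\le\chi\le1$
and $\chi=1$ for $|y|\le\delta$.

\begin{lemma}\label{lem:bound}
For a suitable $\Gamma_0$ there is an isometry $\Omega_j:\cH_j\to\cH$ with the following
properties. Let $\phi_j\in\cH_j$ be given by $e^{-ith}\varphi$ in the rest frame. Then
\begin{equation}\label{eq:rest}
(\Omega_j\phi_j)(t)=\chi e^{-i\Gamma}e^{-ith}\varphi+o(1)
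\end{equation}
in the rest frame, and $(\Omega_j\phi_j)(t)=t^{ic_j}\phi_j(t)+o(1)$ in the frame of
Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
By linearity and density we may assume that $h\varphi=E\varphi$. Put
$\Phi=\chi e^{-i\Gamma}e^{-iEt}\varphi$, and let $A$ be the potential of \eqref{eq:dirac}.
By \eqref{eq:Bsmall},
\[
|\cD_A\Phi|\les t^{-2}|x|\,|\varphi(x)|
\]
pointwise. Let $t_*$ be the time in the original frame. On $\supp\Phi$ it is comparable to
$t$ for large $t$. On each slice of constant $t_*$, the variable $x$ is an affine coordinate
whose Jacobian does not depend on $t_*$. Hence \eqref{eq:cook} applies in both frames and
gives two solutions asymptotic to $\Phi$. Their difference is small along every future
causal vector, so they coincide by Lemma~\ref{lem:small}.

It remains to identify the phase. The integral in $\Gamma$ is the line integral of
$\tilde A$ along the world line, which we may evaluate in the original frame. By
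\eqref{eq:Vj} it equals $-c_j\log t_*$ plus a constant plus $o(1)$. We choose $\Gamma_0$ to
cancel the constant. Then $\Gamma+c_j\log t_*\to0$ for each fixed $x$. Dominated
convergence gives $\Phi=t_*^{ic_j}\phi_j+o(1)$ on the slices of constant $t_*$.
\end{proof}

Let $U_1(t)$ be the propagator of \eqref{eq:one} from time $t_0$. As a form on $H^1$,
\[
\frac d{dt}\,U_1^*(h+B)U_1=U_1^*(\partial_tB)U_1,
\]
and the right-hand side has norm $O(t^{-2})$. Hence there is an operator $h^+$,
self-adjoint on $H^1$, such that
\begin{equation}\label{eq:hplus}
\|U_1(t)^*hU_1(t)-h^+\|\les t^{-1},\qquad
\|F(h)U_1(t)-U_1(t)F(h^+)\|\le C_Ft^{-1}
\end{equation}
for $F\in C_0^\infty(\R)$. In particular, $h^+$ and $h$ have the same spectrum. Its
intersection with $[-1,1]$ is countable.

We first show that eigenvectors of $h^+$ evolve into bound states. The delicate case is
that of the thresholds.

\begin{lemma}\label{lem:eigen}
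If $h^+f=Ef$ with $|E|\le1$, then $e^{iEt}U_1(t)f$ converges to an element of $\ker(h-E)$.
\end{lemma}

\begin{proof}
We pass to a gauge in which the scalar part of $B$ is integrable in time, and the vector
part is integrable for $|x|\le\sqrt t$. Put
\[
\Lambda_1(t,x)=-\int_t^\infty B_0(s,x)\,ds,\qquad C_a=B_a-\partial_a\Lambda_1 .
\]
The integral converges by \eqref{eq:Bsmall}, and the $C_a$ satisfy \eqref{eq:symbol}. Let
$\zeta$ be a smooth cut-off that equals one for $|z|\le1$ and vanishes for $|z|\ge2$. Put
\[
\Lambda_2=\zeta\Big(\frac x{2\sqrt t}\Big)x_aC_a(t,0),\qquad
b_a=\Big(1-\zeta\Big(\frac x{\sqrt t}\Big)\Big)(C_a-\partial_a\Lambda_2).
\]
Then $\partial_t\Lambda_2=O(t^{-3/2})$. For $|x|\le2\sqrt t$,
\[
C_a-\partial_a\Lambda_2=C_a(t,x)-C_a(t,0)=O(t^{-3/2}).
\]
The field $b=(b_1,b_2,b_3)$ is supported in $|x|\ge\sqrt t$, with $|b|\les t^{-1}$ and
$|\partial_{t,x}b|\les t^{-3/2}$.

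Let $\phi=e^{i(\Lambda_1+\Lambda_2)}U_1(t)f$ and $\eta=(\alpha\cdot b)\phi$. We have
\begin{equation}\label{eq:phi}
(i\partial_t-h)\phi=\eta+O(t^{-3/2}),\qquad (h-E)\phi=O(t^{-1}).
\end{equation}
The second relation follows from \eqref{eq:hplus} and
$\nabla(\Lambda_1+\Lambda_2)=O(t^{-1})$.

Let $w=1-\zeta(2x/\sqrt t)$, which equals one on $\supp b$. Then
$D_0(w\phi)=Ew\phi+O(t^{-1/2})$. Since $D_0^2=p^2+1$,
\begin{equation}\label{eq:slow}
\|\nabla(w\phi)\|^2+(1-E^2)\|w\phi\|^2\les t^{-1/2}.
\end{equation}
If $|E|<1$, it follows that $\eta=O(t^{-5/4})$. Hence $e^{ith}\phi(t)$ converges.

Suppose that $|E|=1$. The matrix $\beta$ anticommutes with $\alpha\cdot b$, so
\[
h(\alpha\cdot b)+(\alpha\cdot b)h=2b\cdot p+O(t^{-3/2}).
\]
Together with \eqref{eq:phi} and \eqref{eq:slow}, this gives
\[
h\eta=-E\eta+O(t^{-5/4}),\qquad i\partial_t\eta=E\eta+O(t^{-3/2}).
\]
Therefore
\[
(i\partial_t-h)\Big(\phi-\frac\eta{2E}\Big)=O(t^{-5/4}).
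\]
Since $\eta\to0$, again $e^{ith}\phi(t)$ converges.

In both cases the limit $\varphi$ lies in $\ker(h-E)$, by \eqref{eq:phi} and because $h$ is
closed. Thus $\phi=e^{-iEt}\varphi+o(1)$. Finally, $\Lambda_1+\Lambda_2\to0$ for each fixed
$x$, so the gauge factor may be dropped.
\end{proof}

Next we compare solutions of \eqref{eq:dirac} with solutions of \eqref{eq:one} at low
energies. Put $\eps=\delta^2/128$ and $Q=\one_{[-1-\eps,1+\eps]}(h^+)$.

\begin{lemma}\label{lem:DS}
For every $\psi\in\cH$, the limit of $QU_1(t)^*\chi e^{i\Gamma}\psi(t)$ exists in $L^2$.
\end{lemma}

\begin{proof}
Let $w=w(y)$ be smooth, with $0\le w\le1$, supported in $\delta/2<|y|<3\delta$, and equal
to one for $\delta\le|y|\le2\delta$. We claim that
\begin{equation}\label{eq:maxvel}
\int_{t_0}^\infty\|wU_1(t)f\|^2\,\frac{dt}t\les\|f\|^2,\qquad f\in\Ran Q .
\end{equation}

Let $\|f\|=1$ and $\phi=U_1(t)f$. Choose $F\in C_0^\infty(\R)$ with $F(E)=E$ for
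$|E|\le1+\eps$ and $|F|\le1+2\eps$. By \eqref{eq:hplus},
$h\phi=F(h)\phi+O(t^{-1})$. Using \eqref{eq:comm},
\[
D_0(w\phi)=wh\phi+O(t^{-1})=F(h)w\phi+O(t^{-1}).
\]
Since $D_0^2=p^2+1$, it follows that
\[
\|\nabla(w\phi)\|^2\le8\eps\|w\phi\|^2+Ct^{-1}.
\]
On the other hand,
\[
wY\phi=\nabla(w\phi)-iy\,D_0(w\phi)+O(t^{-1}),
\]
and $\|y\,D_0(w\phi)\|\ge\frac\delta2\|w\phi\|$. As $\sqrt{8\eps}=\delta/4$, we conclude that
\[
\tfrac\delta4\|w\phi\|\le\|wY\phi\|+Ct^{-1/2}.
\]
Now \eqref{eq:maxvel} follows from Proposition~\ref{prop:key} for equation \eqref{eq:one},
because $\|f\|_{H^1}\les1$.

To prove the lemma we may assume, by density, that $\psi$ is regular in the present frame.
Apply Lemma~\ref{lem:cut} to $\psi$ with $b=\chi e^{i\Gamma}$. Take for $A'$ the potential
of \eqref{eq:dirac} and for $A$ that of \eqref{eq:one}. On $\supp b$ we have
$A-A'=-\partial\Gamma$. Hence $\xi_\mu=ie^{i\Gamma}\partial_\mu\chi$ and $\xi_0+y_a\xi_a=0$.
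Therefore $\Phi=\chi e^{i\Gamma}\psi+O(t^{-1})$, and pointwise
\[
|\cD_A\Phi|\les w^2\big(t^{-1}|Y\psi|+t^{-2}|\psi|\big).
\]
By Duhamel's formula and \eqref{eq:maxvel}, for $t_1<t_2$,
\[
\big\|QU_1(t_2)^*\Phi(t_2)-QU_1(t_1)^*\Phi(t_1)\big\|
\les\Big(\int_{t_1}^\infty\|wY\psi\|^2\,\frac{dt}t\Big)^{\frac12}+\frac{\|\psi\|}{t_1}.
\]
The right-hand side tends to zero as $t_1\to\infty$, by Proposition~\ref{prop:key}.
\end{proof}

The last ingredient is a virial argument. It shows that a wave which stays near the
nucleus has energy in $[-1,1]$.

\begin{lemma}\label{lem:virial}
Suppose that $\psi\in\cH$ is small along $(1,y_0)$ whenever $0<|y_0|\le2\delta$. Put
$f(t)=\chi e^{i\Gamma}\psi(t)$. Then
\[
f(t)=F(h)f(t)+o(1)
\]
for every $F\in C_0^\infty(\R)$ that equals one near $[-1,1]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:small}, $\|\one_{\delta'\le|y|\le2\delta}\psi(t)\|\to0$ for every
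$\delta'>0$. Hence $\||x|f(t)\|=o(t)$. By \eqref{eq:Bsmall},
\[
(i\partial_t-h)f=Bf+ie^{i\Gamma}(\alpha^\mu\partial_\mu\chi)\psi=o(t^{-1}).
\]
It follows that $e^{-iTh}f(T)=f(2T)+o(1)$. Both functions are supported in $|x|\le2T$, so
$\||x|e^{-iTh}f(T)\|=o(T)$ as well.

Let $G\in C_0^\infty$ be supported in $(1,\infty)$ or in $(-\infty,-1)$, and put
\[
k(s)=e^{-ish}G(h)f(T),\qquad 0\le s\le T.
\]
Then $\|k(s)\|_{H^1}\les1$. By \eqref{eq:comm}, $\||x|k(s)\|=o(T)$ for $s=0$ and $s=T$.

The dilations $(d_\theta k)(x)=e^{3\theta/2}k(e^\theta x)$ satisfy
$hd_\theta-d_\theta h=(e^\theta-1)d_\theta(h-\beta)$ on $H^1$. Thus
\[
\Big|\la k,(d_\theta-1)k\ra\Big|_{s=0}^{s=T}\Big|
=|e^\theta-1|\,\Big|\int_0^T\la k,d_\theta(h-\beta)k\ra\,ds\Big| .
\]
For $|\theta|\le1$,
\[
|\la k,(d_\theta-1)k\ra|\les|\theta|\big(\||x|k\|\,\|\nabla k\|+\|k\|^2\big).
\]
Dividing by $|\theta|$ and letting $\theta\to0$, we obtain
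\[
\int_0^T\la k,(h-\beta)k\ra\,ds=o(T).
\]
Since $\|\beta\|=1$, the integrand has a fixed sign and modulus at least
$c_G\|G(h)f(T)\|^2$, with $c_G>0$. Hence $G(h)f(T)\to0$.

It remains to exclude escape to infinite energy. If $\psi'$ is a regular solution, then
$\|h\chi e^{i\Gamma}\psi'(t)\|$ is bounded, by Proposition~\ref{prop:key}. Approximating
$\psi$ by such solutions gives
\[
\lim_{R\to\infty}\ \sup_{t\ge t_0}\|\one_{|h|>R}f(t)\|=0 .
\]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The isometries $\Omega_0,\dots,\Omega_N$ have mutually orthogonal ranges. Indeed, in the
original frame $\Omega_j\phi_j$ concentrates at $y=v_j$ for $j\ge1$. By \eqref{eq:vel}, the
limiting distribution of $y$ for $\Omega_0\phi_0$ has no atoms. It therefore suffices to
show that a solution $\psi$ orthogonal to all the ranges is zero.

By Proposition~\ref{prop:away}, $\psi$ is small along every future causal vector that is
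not parallel to a world line. Fix $j\ge1$ and pass to the rest frame of the $j$th nucleus.
Then Lemma~\ref{lem:virial} applies to $f(t)=\chi e^{i\Gamma}\psi(t)$. By \eqref{eq:hplus},
\begin{equation}\label{eq:last}
U_1(t)^*f(t)=F(h^+)U_1(t)^*f(t)+o(1)
\end{equation}
for every $F$ as in that lemma. Taking $F$ supported in $[-1-\eps,1+\eps]$, we deduce from
Lemma~\ref{lem:DS} that $U_1(t)^*f(t)$ has a limit $f_\infty$. By \eqref{eq:last}, the
spectral measure of $f_\infty$ with respect to $h^+$ is supported in $[-1,1]$.

The spectrum of $h^+$ in this interval is countable, so $f_\infty$ is an orthogonal sum of
eigenvectors. Lemma~\ref{lem:eigen} now gives
\[
f(t)=e^{-ith}\varphi+o(1)
\]
with $\varphi$ in the point spectral subspace of $h$. Let $\phi_j\in\cH_j$ correspond to
$\varphi$. By \eqref{eq:rest},
\[
0=\la\psi,\Omega_j\phi_j\ra=\lim_{t\to\infty}\la f(t),e^{-ith}\varphi\ra=\|\varphi\|^2 .
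\]
Thus $f(t)\to0$, and $\psi$ is small along the direction of the $j$th world line. This
holds for every $j$, so $\psi=0$ by Lemma~\ref{lem:small}.
\end{proof}

\section{The proof of Proposition~\ref{prop:key}}\label{sec:key}

Put $\lambda_j=(1-|v_j|^2)^{-1/2}$ and $\ell_j(y)=\lambda_j(1-v_j\cdot y)$. Up to a
constant, $t\ell_j(x/t)$ is the time in the rest frame of the $j$th nucleus. We begin by
joining these functions in a concave way.

\begin{lemma}\label{lem:g}
There is a smooth concave function $g$ on $\R^3$ with the following properties. Here
$\tau(t,x)=tg(x/t)$ and $n_\mu=\partial_\mu\tau$.

\textup{(i)} $g=\ell_j$ near $v_j$ for each $j\in J$.

\textup{(ii)} The Hessian of $g$ is negative definite on $K$.

\textup{(iii)} $n_0-|(n_1,n_2,n_3)|\ge c>0$, and $|\partial^\sigma n|\les t^{-|\sigma|}$ for
$|\sigma|\le2$.
\end{lemma}

\begin{proof}
Fix $r_0<1$ larger than all $|v_j|$, and let $g_0(r)=\sqrt{1-r^2}$ for $r=|y|\le r_0$. For a
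decreasing radial function $g_0$, the quantity in (iii) is $g_0+(1-r)g_0'$. Its derivative
in $r$ is $(1-r)g_0''$. For $r\le r_0$ it equals $\sqrt{(1-r)/(1+r)}$.

Extend $g_0$ smoothly so that $g_0''<0$ everywhere, $g_0''$ is a constant multiple of
$r^{-3}$ for large $r$, and
\[
\int_{r_0}^\infty|g_0''|\,dr<\sqrt{\frac{1-r_0}{1+r_0}} .
\]
Then $g_0$ has a negative definite Hessian and satisfies the first part of (iii). It also
satisfies the second part, since for large $|y|$ the corresponding function $\tau$ is a
linear combination of $t$, $|x|$ and $t^2/|x|$.

The graph of $\ell_j$ is the tangent plane to that of $g_0$ at $v_j$. Hence $e_j=\ell_j-g_0$
is nonnegative and strictly convex, and it vanishes only at $v_j$. Let $\Theta$ be a smooth,
concave, nondecreasing function with $\Theta(s)=s$ for $s\le1$ and $\Theta$ constant for
$s\ge2$. For small $\eps_1>0$ the sets $\{e_j\le2\eps_1\}$, $j\in J$, are disjoint and do
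not meet $K$. Put
\[
g=g_0+\eps_1\Theta(e_j/\eps_1)\quad\text{on }\{e_j\le2\eps_1\},\qquad
g=g_0+\eps_1\Theta(2)\quad\text{elsewhere}.
\]
On the $j$th set,
\[
\nabla^2g=(1-\Theta')\nabla^2g_0+\eps_1^{-1}\Theta''\,\nabla e_j\otimes\nabla e_j\le0 .
\]
Properties (i) and (ii) are clear. As $\eps_1\to0$, $g-g_0$ tends to zero in $C^1$, and its
gradient is supported in a fixed ball. So (iii) persists.
\end{proof}

By Lemma~\ref{lem:prop}(a), it suffices to work on $t\ge t_1$ with $t_1$ large. Each nucleus
then lies well inside the cone where $g=\ell_j$. In that cone
\[
n^\mu\partial_\mu=\lambda_j(\partial_t+v_j\cdot\nabla),
\]
which annihilates $V_j$. Outside the cone, $V_j$ satisfies \eqref{eq:symbol}. Hence, with
$S_{\nu\mu}=\partial_\nu\partial_\mu\tau$,
\begin{equation}\label{eq:nV}
|n^\mu\partial_\mu V|\les t^{-2}\ \text{ everywhere},\qquad
|V|+t|\partial V|\les t^{-1}\ \text{ on }\supp S .
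\end{equation}

Let $\psi$ be a regular solution, and put
\[
\eta=n^\mu\partial_\mu\psi,\qquad M(t)=\|\psi(t)\|_{H^1}.
\]
By Hardy's inequality, $\|\partial_t\psi\|\les M$. The next lemma reduces the $H^1$ bound to
a bound on $\eta$.

\begin{lemma}\label{lem:ell}
$M(t)\les\|\eta(t)\|+\|\psi(t)\|$ uniformly for $t\ge t_1$.
\end{lemma}

\begin{proof}
We have $i\eta=L\psi$, where $L=n^0(D_0+V)-n^ap_a$. Take a smooth partition of unity
$1=\chi_0+\sum_{j\in J}\chi_j$ in $y$. Here $\chi_j$ is supported in a small neighborhood of
$v_j$ where $g=\ell_j$, and $\chi_0$ vanishes near every $v_j$ with $j\in J$. The commutators
of $L$ with these functions are uniformly bounded.

On $\supp\chi_j$, the operator $\lambda_j^{-1}L$ differs from $D_0+V_j-v_j\cdot p$ by a
bounded term. The latter operator is a translate of the fixed operator $K_j$ of the
appendix, whose graph norm is equivalent to the $H^1$ norm.

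On $\supp\chi_0$ the potential is bounded. By (iii), $|(n^a)|/n^0\le1-c'$ for some $c'>0$,
and therefore
\[
\|\alpha\cdot p\,f-(n^a/n^0)p_af\|\ge c'\|\nabla f\| .
\]
Summing the resulting bounds on $\|\chi_j\psi\|_{H^1}$ proves the lemma.
\end{proof}

We now differentiate the equation $\alpha^\nu\partial_\nu\psi+i(\beta+V)\psi=0$ along $n$.
In the sense of distributions,
\[
\alpha^\nu\partial_\nu\eta+i(\beta+V)\eta
=\alpha^\nu S_{\nu\mu}\partial^\mu\psi-i(n^\mu\partial_\mu V)\psi .
\]
Near a nucleus this is justified in coordinates moving with it, in which $V_j$ does not
depend on time. The right-hand side lies in $C(L^2)$, so Lemma~\ref{lem:prop}(b) applies.
Writing $\bar\psi=\psi^*\beta$ and using \eqref{eq:nV}, we get
\begin{equation}\label{eq:charge}
\frac d{dt}\|\eta\|^2=2\,\mathrm{Re}\int n_\lambda S_{\nu\mu}\,
\partial^\lambda\bar\psi\,\gamma^\nu\,\partial^\mu\psi\,dx+O(t^{-2}M^2).
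\end{equation}
The integral on the right has no sign. It acquires one if the indices $\lambda$ and $\nu$
are exchanged, and the following identity allows us to exchange them.

\begin{lemma}\label{lem:gordon}
Let $\psi_1\in H^1_{\rm loc}$ and $\psi_2\in L^2_{\rm loc}$ on an open subset of $\R^4$.
Suppose that $\gamma^\rho\partial_\rho\psi_k=-i\psi_k+r_k$ with $r_k\in L^2_{\rm loc}$. Then
\begin{align*}
\partial^\lambda\bar\psi_1\gamma^\nu\psi_2-\partial^\nu\bar\psi_1\gamma^\lambda\psi_2
&=\partial_\rho\Big(\bar\psi_1\big(m^{\lambda\rho}\gamma^\nu
-\tfrac12\gamma^\nu\gamma^\rho\gamma^\lambda\big)\psi_2\Big)\\
&\quad-\tfrac12\big(\bar r_1\gamma^\nu\gamma^\lambda\psi_2
+\bar\psi_1\gamma^\nu\gamma^\lambda r_2\big).
\end{align*}
\end{lemma}

\begin{proof}
By mollification we may take the $\psi_k$ smooth. We have
$\partial_\rho\bar\psi_1\gamma^\rho=i\bar\psi_1+\bar r_1$. Anticommute $\gamma^\rho$ to the
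left when the derivative falls on $\bar\psi_1$, and to the right when it falls on $\psi_2$.
This gives
\begin{align*}
\partial_\rho(\bar\psi_1\gamma^\nu\gamma^\rho\gamma^\lambda\psi_2)
&=2\,\partial^\nu\bar\psi_1\gamma^\lambda\psi_2+2\,\bar\psi_1\gamma^\nu\partial^\lambda\psi_2\\
&\quad-(i\bar\psi_1+\bar r_1)\gamma^\nu\gamma^\lambda\psi_2
-\bar\psi_1\gamma^\nu\gamma^\lambda(-i\psi_2+r_2).
\end{align*}
The mass terms cancel. Now substitute
\[
\bar\psi_1\gamma^\nu\partial^\lambda\psi_2=\partial^\lambda(\bar\psi_1\gamma^\nu\psi_2)
-\partial^\lambda\bar\psi_1\gamma^\nu\psi_2 .\qedhere
\]
\end{proof}

We apply this near $\supp S$ with $\psi_1=\psi$ and $\psi_2=\partial^\mu\psi$. Then
$r_1=-i\beta V\psi$ and $r_2=\partial^\mu r_1$. By \eqref{eq:nV}, their $L^2$ norms on
$\supp S$ are $O(M/t)$.

Multiply the identity by $n_\lambda S_{\nu\mu}$ and integrate over $[t_1,t]\times\R^3$. By
(iii), this factor is $O(t^{-1})$ and its derivatives are $O(t^{-2})$. The divergence term
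therefore contributes boundary terms of size $O(M^2/t)$, and an interior term of size
$O(M^2/t^2)$ per unit time. The terms with $r_1$ and $r_2$ are also $O(M^2/t^2)$ per unit
time.

Up to these errors, the integrand in \eqref{eq:charge} may be replaced by
\begin{equation}\label{eq:good}
S_{\nu\mu}\,(\partial^\nu\psi)^*(n_\lambda\alpha^\lambda)\,\partial^\mu\psi
=\frac1t\,(\partial_a\partial_bg)(y)\,(Y_a\psi)^*(n_\lambda\alpha^\lambda)\,Y_b\psi .
\end{equation}
Here we used
\[
S_{\nu\mu}\xi^\nu\xi^\mu=t^{-1}(\partial_a\partial_bg)(\xi^a-y_a\xi^0)(\xi^b-y_b\xi^0)
\]
and $\partial^a=-\partial_a$. By (iii), $n_\lambda\alpha^\lambda\ge c$ as a Hermitian matrix.
Since $g$ is concave and satisfies (ii), the expression \eqref{eq:good} is at most
$-c_1t^{-1}\one_K(y)|Y\psi|^2$ for some $c_1>0$. We arrive at
\begin{multline*}
\|\eta(t)\|^2+2c_1\int_{t_1}^t\|\one_KY\psi(s)\|^2\,\frac{ds}s\\
\le CM(t_1)^2+\frac Ct\,M(t)^2+C\int_{t_1}^tM(s)^2\,\frac{ds}{s^2}.
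\end{multline*}
By Lemma~\ref{lem:ell} and conservation of $\|\psi\|$, the term $CM(t)^2/t$ can be absorbed
when $t_1$ is large. Gronwall's inequality then gives $M(t)\les M(t_1)$. Inserting this
bound on the right controls the integral on the left. This proves
Proposition~\ref{prop:key}, and Theorem~\ref{thm:energy} is the case $B=0$. \qed

\section{Appendix: construction of the propagator}

We prove Lemma~\ref{lem:prop}. First suppose that $J=\{j\}$. In the variable
$z=x-q_j(t)$, the equation becomes $i\partial_t\psi=(K_j+B)\psi$ with
\[
K_j=(\alpha-v_j)\cdot p+\beta-\kappa_j\,\frac{1-\alpha\cdot v_j}{\rho_j(z)} .
\]
We may assume that $v_j=(v,0,0)$. Put $z'=(\lambda_jz_1,z_2,z_3)$, so that
$\rho_j(z)=|z'|/\lambda_j$. Let $R=(\lambda_j(1-v\alpha^1))^{1/2}$. Then
\[
R\alpha^1R=\lambda_j(\alpha^1-v),\qquad R\alpha^2R=\alpha^2,\qquad
R\alpha^3R=\alpha^3,\qquad R\beta R=\beta .
\]
In the variable $z'$ we therefore have
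\[
K_j=R\,(D_0-\kappa_j/|z'|)\,R .
\]
Since $R$ is a constant positive definite matrix, $K_j$ is self-adjoint on $H^1$. The
multiplier $B$ is strongly continuous in $t$ on both $L^2$ and $H^1$. The Dyson series
now gives (a). The case $J=\emptyset$ is the same, with $D_0$ in place of $K_j$.

Any regular solution, for any $J$, satisfies
\[
\partial_t|\psi|^2+\nabla\cdot(\psi^*\alpha\psi)=0,\qquad |\psi^*\alpha\psi|\le|\psi|^2 .
\]
This implies conservation of the norm, uniqueness, and (c).

Now let $J$ be arbitrary. On a given compact time interval the nuclei remain at distance at
least $10r$ from each other, for some $r>0$. At time $s$, use a smooth partition of unity to
write $f\in H^1$ as $\sum_{j\in J}f_j$, where $f_j$ vanishes within distance $3r$ of $q_k(s)$
for all $k\ne j$. For $|t-s|\le r$, evolve $f_j$ after cutting off each $V_k$, $k\ne j$,
smoothly inside the ball of radius $2r$ about $q_k(s)$, so as to remove its singularity. By
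(c), the solution vanishes on these balls. It therefore solves the original equation. Summing
over $j$ and iterating in both time directions proves (a).

By Hardy's inequality, $D_0+V$ maps $L^2$ to $H^{-1}$. So a solution as in (b) has its time
derivative in $L^1_{\rm loc}(H^{-1})$. Its pairing with a regular solution may therefore be
differentiated by the product rule, which gives (b).

For (d), replace each $\rho_j$ by $(\rho_j^2+k^{-2})^{1/2}$ and transform the resulting smooth
potentials as covectors. In every frame they converge pointwise as $k\to\infty$, and they are
dominated by $C\sum_j|x-q_j(t)|^{-1}$. By Hardy's inequality and Duhamel's formula, the
propagators converge strongly, locally uniformly in time.

For a smooth potential, solutions with $C_0^\infty$ data are smooth, and their supports meet
every spacelike hyperplane in a compact set. By the divergence theorem their norms agree in
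any two frames. By density, the $k$th solution with data $f\in L^2$ in one frame has data $f_k$
in a second frame, with $\|f_k\|=\|f\|$. Let $f'$ be a weak limit point of the $f_k$. Then the
solution of the singular equation with data $f$ coincides, in $L^2_{\rm loc}(\R^4)$, with the
solution in the second frame that has data $f'$. Moreover $\|f'\|\le\|f\|$. Exchanging the two
frames gives equality. \qed

\end{document}
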